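\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\calT}{\mathcal T}
\newcommand{\cat}{\mathbin{\sharp}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A contraction principle for the flow of networks by curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the curvature flow of planar networks with triple junctions does not increase a distance built from Hamiltonian spectral invariants. The estimate involves neither the curvature nor the number or size of the edges. We deduce that well-prepared fine hexagonal networks follow the Lagrangian mean curvature flow of area preserving maps, and that the flow is unique and stable for merely continuous initial networks of zero area.
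\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the stability of networks of curves that move by curvature. We prove that the flow is a contraction for a suitable distance. We then apply this to two situations with no uniform control of the geometry: networks with very many cells, and initial networks that are only continuous.

If $V$ denotes the normal velocity and $k$ the curvature, the flow is
\begin{equation}\label{flow}
V=k\ \text{ on each edge},\qquad \text{fixed angles in $(0,\pi)$ at each triple junction}.
\end{equation}
Bronsard and Reitich \cite{BR} derived it formally from the vector-valued Allen--Cahn equation and proved short time existence. The relation between the two equations was studied for triods by S\'aez Trumper \cite{Sa}, and later in \cite{LS,FM,LT}. For the theory of \eqref{flow} we refer to \cite{MNT,MMN,MNPS}.

For a single curve, uniqueness and stability come from the comparison principle, even for Jordan curves of zero area \cite{La1,La2}. This principle is of no use for comparing networks, since two nearby triple junctions always intersect. The known substitutes are linear parabolic theory \cite{BR,GMP} and the relative entropy method \cite{FHLS}. Their constants depend on the regularity of one of the solutions and on its shortest edge. Flows out of piecewise $C^2$ networks with arbitrary junctions were constructed in \cite{INS,LMPS}, using self-similar solutions such as those of \cite{SS}. The uniqueness statement in \cite{Sa} assumes bounds on the motion of the junction. That paper closes by asking, among other things, for a flow with arbitrary initial data, and whether its hypothesis $|k|\le C/\sqrt t$ can be dropped.

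Our main result, Theorem \ref{main}, is a replacement for the comparison principle. It says that a distance $d$, which has the dimension of an area, is nonincreasing along any two solutions of \eqref{flow} with the same graph and the same angles. To see why one might expect this, write an infinitesimal normal variation of a solution as $\partial_sf$. Then $f$ solves a heat equation on the network with Kirchhoff conditions, so $\max f-\min f$ does not increase. Networks at a finite distance need not be graphs over each other, and there is no function $f$. Floer theory nevertheless provides numbers that play the roles of $\max f$ and $\min f$. We show that they obey the maximum principle, and that the junctions contribute with a favorable sign because the angles are less than $\pi$.

As applications, Theorem \ref{rough} gives uniqueness and stability for continuous initial data. Theorem \ref{honey} identifies the continuum limit of the flow of hexagonal networks: for cells of equal area, it is the mean curvature flow of a Lagrangian surface in a four-dimensional torus. Corollary \ref{triods} answers the two questions from \cite{Sa} for the sharp interface flow of triods of finite length. All our results concern time intervals without topological changes.

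Several ingredients have earlier sources. The analogy between networks and Lagrangian mean curvature flow is used in \cite{INS}. The index of an intersection point was used to determine the sign of a difference of angles by Thomas and Yau \cite{TY}, in their uniqueness theorem for special Lagrangians. Testing a compact set with Hamiltonians that vanish near it is in the spirit of \cite{EP,Va}. Fragmentation is used to obtain $C^0$ bounds on spectral invariants in \cite{Se}. Uniformly sheared honeycombs were computed by Princen \cite{Pr}.

Section \ref{not} contains the definitions, the statements, and the facts that we quote from symplectic topology. The three theorems are proved in Sections \ref{pfmain}, \ref{pfrough} and \ref{pfhoney}, and the corollary in Section \ref{pfcor}. Section \ref{fin} lists some open problems.

\section{Notation and Results}\label{not}

Fix a closed surface $M$ of positive genus with an area form $\omega$, and a connected open set $S\subset M$ such that $\pi_1(S)\to\pi_1(M)$ is injective. We assume that $S$ has an atlas in which $\omega=dx\wedge dy$ and the changes of charts are translations. Thus lengths and directions make sense in $S$. Let $G$ be a finite connected graph in which every vertex has order three and every edge lies on a cycle.

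\begin{itemize}
\item A \emph{network} $N$ modelled on $G$ is an embedding $G\to S$, up to reparametrization of the edges, that is a smooth immersion on each closed edge. We require that the three angles at each vertex lie in $(0,\pi)$, and that some cycle be noncontractible in $S$.
\item Two networks have the \emph{same angles} if the cyclic orders and the angles agree at each vertex of $G$.
\item On an oriented edge $s$ is the arclength. The normal is the tangent turned by $+\pi/2$, so $k\,ds$ is the differential of the tangent angle.
\item A \emph{flow with defect $r$} is a smooth family of networks $N_t$ with constant angles and $V=k+\partial_sr$. Here $r$ is continuous on $N_t$, and smooth on each closed edge jointly with $t$. A \emph{flow} is a flow with defect $0$. We write $\osc r=\max r-\min r$.
\end{itemize}

\begin{rem}\label{double}
This setting covers flat tori, and planar networks without end-points for as long as a bounded face contains a fixed hole. It also covers fixed end-points $P^1,\dots,P^m$, $m\geq2$, on the boundary of a smooth, bounded, strictly convex domain $\Omega$, as follows.

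Take $\overline\Omega$ and $-\overline\Omega$, and identify each $P^j$ with $-P^j$. Near that point use the chart equal to $z$ on the first copy and to $z+2P^j$ on the second. A slight thickening gives $S$, and gluing a one-holed torus to each boundary circle gives $M$. Let $N\subset\overline\Omega$ be connected and meet $\partial\Omega$ exactly at its end-points. Suppose that each edge separates two different components of $\Omega\setminus N$, as is the case for triods and for all trees. We then identify $N$ with its double $N\cup(-N)$, in which every edge lies on a cycle. A flow with fixed end-points doubles to a smooth flow for positive times. Indeed, the odd extension of a solution of $v_t=v_{xx}/(1+v_x^2)$, $v(0,t)=0$, is again a classical solution.
\end{rem}

\begin{teo}\label{main}
There is a pseudo-distance $d$ with values in $[0,\infty]$ on the networks modelled on $G$ that has the following properties.
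\begin{enumerate}
\item[(a)] If $N^0_t$ and $N^1_t$, $t\in[a,b]$, are flows with the same angles, then $d(N^0_t,N^1_t)$ is nonincreasing. More generally, if they have defects $r^0$ and $r^1$, then
\[
d(N^0_b,N^1_b)\le d(N^0_a,N^1_a)+\int_a^b(\osc r^0+\osc r^1)\,dt.
\]
\item[(b)] Let $N_u$, $u\in[0,1]$, be any smooth family of networks with $V=\partial_sf$, where $f$ is continuous on $N_u$. Then
\[
d(N_0,N_1)\le\int_0^1\osc f\,du\le\int_0^1\!\!\int_{N_u}|V|\,ds\,du.
\]
\item[(c)] Let $D\subset S$ be a smooth closed disc disjoint from $N'$. If $N\cap D$ is a single arc of an edge and cuts $D$ into two pieces of area at least $A$, then $d(N,N')\ge A$. In particular, $d(N,N')=0$ only if $N=N'$ as sets.
\end{enumerate}
\end{teo}

For trees with fixed end-points a function $f$ as in (b) always exists. The theorem then has the following elementary consequence. Suppose that at some time two evolving triods with the same end-points and angles can be deformed into each other sweeping an area less than $A$. Then, at all later times, each of them meets every disc that the other cuts into two pieces of area at least $A$. In general $d$ is finite only if corresponding closed faces have equal areas.

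A \emph{continuous network} is a continuous map $\sigma:G\to S$ whose image is a finite topological graph, and which is one-to-one over the open edges of that graph. The edges may have infinite length, and parts of $G$ may be collapsed to points. A flow $N_t$, $t\in(0,T]$, \emph{starts from} $\sigma$ if suitable parametrizations converge uniformly to $\sigma$ as $t\to0$. Write $\omega=d\lambda$ near $\sigma(G)$. The \emph{flux} between two networks $N^0,N^1$ close to $\sigma$ assigns to each cycle of $G$ the signed area $\oint_{N^1}\lambda-\oint_{N^0}\lambda$ between its two images.

\begin{teo}\label{rough}
Let $N_t$, $t\in(0,T]$, be a flow starting from a continuous network $\sigma$ whose image has zero area.
\begin{enumerate}
\item[(i)] Every flow with the same angles that starts from $\sigma$ coincides with $N_t$ as a family of sets.
\item[(ii)] Let $N^n_t$, $t\in(0,T]$, be flows with the same angles as $N_t$, starting from continuous networks $\sigma_n$ that converge uniformly to $\sigma$. If the flux between $N^n_t$ and $N_t$ vanishes for small $t$, then $\sup_td(N^n_t,N_t)\to0$.
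\end{enumerate}
\end{teo}

Next identify $\rr^2$ with $\cc$. Put $e_j=e^{2\pi ij/3}$ for $j=0,1,2$, let $\Lambda$ be the lattice generated by the differences of the $e_j$, and let $\TT=\cc/\Lambda$. For $\epsilon=1/n$, let $G_\epsilon\subset\TT$ be the hexagonal graph with edges $[x,x+\epsilon e_j]$, $x\in\epsilon\Lambda$. For diffeomorphisms $\Phi(\cdot,t)$ of $\TT$ isotopic to the identity, consider the equation
\begin{equation}\label{limit}
\omega(\partial_t\Phi,D\Phi\,\cdot)+d\arg\partial\Phi=0,
\end{equation}
where $\partial,\bar\partial$ are the complex derivatives. Set
\[
\mu=\bar\partial\Phi/\partial\Phi,\qquad l_j=|\partial\Phi|\,\big(1+2\operatorname{Re}(\mu e_j)\big).
\]

\begin{teo}\label{honey}
Let $\Phi$ be a smooth solution of \eqref{limit} on $[0,T]$ with $l_0,l_1,l_2>0$. For small $\epsilon$ there are networks $\tilde N^\epsilon_0$ in $\TT$, modelled on $G_\epsilon$ and with angles of $120^\circ$, such that the flow starting from $\tilde N^\epsilon_0$ satisfies:
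\begin{enumerate}
\item[(i)] it has no singularity up to time $T$;
\item[(ii)] its vertex with label $x$ stays within $C\epsilon$ of $\Phi(x,t)$;
\item[(iii)] its edge with label $[x,x+\epsilon e_j]$ has length $\epsilon\,(l_j(x,t)+o(1))$, uniformly for $\epsilon^2\le t\le T$.
\end{enumerate}
The same holds for all initial networks $N^\epsilon_0$ with angles of $120^\circ$ and $d(N^\epsilon_0,\tilde N^\epsilon_0)=o(\epsilon^2)$ that are $o(1)$-close to $\tilde N^\epsilon_0$ in $C^1$ after dilation by $1/\epsilon$.
\end{teo}

\begin{rem}
If $\Phi$ preserves area, its graph $\{(\bar x,\Phi(x))\}$ is Lagrangian, with Lagrangian angle $\arg\partial\Phi$ up to a constant. Equation \eqref{limit} then says exactly that \emph{the graph moves by mean curvature}. By Wang \cite{Wa}, this flow exists for all time and remains the graph of an area preserving diffeomorphism, and $\min|\partial\Phi|^{-1}=\min\sqrt{1-|\mu|^2}$ does not decrease. So Theorem \ref{honey} applies for every $T$ when $|\mu|<1/2$ initially, that is, when the ratio of the singular values of $D\Phi(\cdot,0)$ is less than $3$.
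\end{rem}

\begin{cor}\label{triods}
Let $\calT_0$ consist of three simple rectifiable arcs that join a point $O\in\Omega$ to $P^1,P^2,P^3$, and meet each other and $\partial\Omega$ nowhere else. For some $T>0$, exactly one flow of triods on $(0,T]$, with fixed end-points and angles of $120^\circ$, starts from $\calT_0$. On common time intervals it depends continuously on $\calT_0$, from the uniform topology to $d$.
\end{cor}

If the arcs are $C^2$ with distinct tangents at $O$, this flow must be the one constructed in \cite{LMPS}. Its blow-up at $(O,0)$ is therefore the self-similar solution of \cite{SS}, with no curvature bound assumed.

\medskip
We now describe the tools. A Hamiltonian is a smooth function $H(u,z)$ on $[0,1]\times M$. It defines a vector field by $\iota_{X_H}\omega=dH$, a flow $\varphi^u_H$, and a time-one map $\varphi_H$. With this convention the flow turns counterclockwise around a maximum. We write $H\cat K$ for the concatenation (first $H$, then $K$, with time reparametrized), and $\bar H(u,z)=-H(1-u,z)$. An \emph{orbit} is a closed contractible trajectory $z:[0,1]\to M$. Its action is $\int H(u,z(u))\,du+\int_D\omega$, where $D$ is a disc spanning it. Rotation along an orbit is measured in a frame that extends over $D$.

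The following properties of the spectral invariant $c(H)$ of the fundamental class are known. For (c1)--(c3) see \cite{Sc,Oh}, and for the description of the index in dimension two see \cite[Appendix]{HWZ}. For (c4) see \cite{FGS}. For (c5) see \cite{Le,LZ} and \cite[Theorem E]{KS}.

\begin{lem}\label{facts}\leavevmode
\begin{enumerate}
\item[(c1)] $c(0)=0$ and $c(H)-c(K)\le\int_0^1\max_M(H-K)\,du$.
\item[(c2)] $c(H\cat K)\le c(H)+c(K)$. The number $c(H)$ depends only on the mean value of $H$ and on the homotopy class, with fixed ends, of the path $\varphi^u_H$.
\item[(c3)] If $H$ is nondegenerate, $c(H)$ is the action of an orbit with the Conley--Zehnder index of a maximum of a $C^2$-small Morse function. Along such an orbit the linearized flow turns every nonzero vector by an angle in $(0,2\pi)$.
\item[(c4)] If $H$ is supported in finitely many disjoint open discs of total area $\eta<|M|/2$, then $c(H)+c(\bar H)\le2\eta$.
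\item[(c5)] Each smooth noncontractible simple closed curve $L$ has a spectral invariant $c_L\le c$. It satisfies (c2), and $c_L(H)=0$ if $H$ vanishes on $L$. If a disc is disjoint from $\varphi_K(L)$, and $L$ meets it in one arc that cuts it into two pieces of area at least $A$, then $c_L(K)+c_L(\bar K)\ge A$.
\end{enumerate}
\end{lem}

We say that $K$ \emph{carries} $N$ to $N'$ if it has compact support in $S$ and $\varphi_K$ maps each oriented edge of $N$ onto the corresponding one of $N'$. The distance of Theorem \ref{main} is defined by
\begin{align*}
\ell(K;N)&=\inf\{c(H\cat K):\ H\text{ vanishes in a neighborhood of }N\},\\
d(N,N')&=\inf\{\ell(K;N)+\ell(\bar K;N'):\ K\text{ carries $N$ to }N'\}.
\end{align*}

\section{Proof of Theorem \ref{main}}\label{pfmain}

We need three lemmas.

\begin{lem}\label{ext}
Let $f$ be continuous on a network and smooth on its closed edges. Suppose that at each junction the derivatives of $f$ along the three edges are values of one linear form. Then $f$ extends to a smooth function, with smooth dependence on parameters.

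Consequently, for a smooth family of networks $N_t$, $t\in[a,b]$, there are compactly supported vector fields $X_t$ on $S$ whose flow $\rho_t$ maps $N_a$ to $N_t$, and such that $\alpha_t=\iota_{X_t}\omega$ is closed near $N_t$. On $N_t$ we have $\alpha_t=-V\,ds$.
\end{lem}

\begin{proof}
At a junction the edges are pairwise transverse. So there are local coordinates in which they lie on the lines $y=0$, $x=0$ and $x=y$. Assume $f(0)=0$, and extend the three restrictions of $f$ to smooth functions $f_1(x),f_2(y),f_3(x)$. By hypothesis $q(x)=(f_3-f_1-f_2)(x)/x^2$ is smooth, and $f_1(x)+f_2(y)+xy\,q(x)$ is a local extension. A partition of unity gives a global one.

At a junction $O(t)$ the form $-V\,ds$ is the restriction of $\iota_{O'}\omega$. We can therefore extend its multivalued primitive to a neighborhood of $N_t$, in such a way that the branches differ by constants. Let $\alpha_t$ be the differential of the extension, cut off away from $N_t$. Then $X_t$ has normal component $V$ on the edges and equals $O'$ at each junction.
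\end{proof}

\begin{lem}\label{vary}
Let $F_t$, $t\in[a,b]$, be a smooth family of Hamiltonians, and let $m(t)$ be continuous. Suppose that
\[
\int_0^1\partial_tF_t(u,z(u))\,du\le m(t)
\]
for every orbit $z$ of $F_t$ of action $c(F_t)$ along which no vector turns by a negative angle. Then $c(F_b)-c(F_a)\le\int_a^bm\,dt$.
\end{lem}

\begin{proof}
Take a finite-dimensional space of autonomous Hamiltonians whose vector fields span every tangent space. By Sard's theorem, for each $t$ the Hamiltonian $F_t\cat P$ is nondegenerate for almost every small $P$ in this space. By Fubini's theorem there are $P_n\to0$ such that $F_t\cat P_n$ is nondegenerate for almost every $t$.

The function $c_n(t)=c(F_t\cat P_n)$ is Lipschitz by (c1). Near a nondegenerate time the orbits form finitely many smooth branches of constant index. Along each branch the derivative of the action is the integral of $\partial_tF_t$. By (c3), for almost every $t$, the derivative $c_n'(t)$ equals this integral along an orbit of action $c_n(t)$ on which all vectors turn by positive angles.

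As $n\to\infty$ and $t_n\to t$, such orbits subconverge to orbits of $F_t$ as in the hypothesis. Hence $c_n'\le m+o(1)$ almost everywhere, uniformly in $t$. It remains to integrate and let $n\to\infty$.
\end{proof}

Suppose that a diffeomorphism maps one network to another with the same angles, and preserves $\omega$ at a junction. Its differential there agrees with a rotation on three directions and has determinant one, so \emph{it is a rotation}. If the diffeomorphism is the end of an isotopy of $S$, the total angle by which the isotopy turns the tangent is therefore a continuous function on the whole network. We call it the \emph{turning function}. At a junction all vectors are turned by this same angle.

\begin{lem}\label{path}
Let $N^0_t,N^1_t$ be as in Theorem \ref{main}(a), and let $K$ carry $N^0_a$ to $N^1_a$. There is a smooth family $K_t$, with $K_a=K\cat0$, such that $K_t$ carries $N^0_t$ to $N^1_t$. If $\vartheta_t$ is its turning function and $Q_t(w)=\int_0^1\partial_tK_t(u,\varphi^u_{K_t}(w))\,du$, then
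\begin{equation}\label{Q}
Q_t=-\vartheta_t+r^0-r^1\circ\varphi_{K_t}+\kappa(t)\qquad\text{on }N^0_t
\end{equation}
for a continuous function $\kappa(t)$.
\end{lem}

\begin{proof}
Let $\rho^i_t$ and $\alpha^i_t$ be given by Lemma \ref{ext}. The map $g_t=\rho^1_t\,\varphi_K\,(\rho^0_t)^{-1}$ sends $N^0_t$ to $N^1_t$ and preserves $\omega$ near $N^0_t$. Let $\vartheta_t$ be its turning function. Since $d\vartheta_t=g_t^*(k\,ds)-k\,ds$, we have
\begin{equation}\label{exact}
g_t^*\alpha^1_t-\alpha^0_t=d(-\vartheta_t+r^0-r^1\circ g_t)\qquad\text{on }N^0_t.
\end{equation}
The left side is closed near $N^0_t$, and hence exact near $N^0_t$.

We now correct $g_t$ away from the network. The area forms $(\rho^1_t\varphi_K)^*\omega$ and $(\rho^0_t)^*\omega$ differ by $d\beta_t$, where
\[
\beta_t=\int_a^t(\rho^0_\tau)^*(g_\tau^*\alpha^1_\tau-\alpha^0_\tau)\,d\tau.
\]
This form has compact support and is exact near $N^0_a$. Subtracting a compactly supported differential, we make it vanish near $N^0_a$. Moser's argument gives diffeomorphisms $m_t$, equal to the identity near $N^0_a$ and with $m_a=\mathrm{id}$, such that $\varphi_t=\rho^1_t\varphi_Km_t(\rho^0_t)^{-1}$ preserves $\omega$.

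The symplectic flux in $H^1_c(S)$ of the path $\varphi_\tau$, $a\le\tau\le t$, restricts to zero on $N^1_t$ by \eqref{exact}. So it is represented by closed compactly supported forms $b_t$ that vanish near $N^1_t$, depend smoothly on $t$, and satisfy $b_a=0$. Compose $\varphi_t$ on the left with the time-one map of the vector field dual to $-b_t$. The new path, still called $\varphi_t$, has zero flux at all times. It is thus generated by compactly supported functions $E_t$. It still agrees with $g_t$ near $N^0_t$.

Let $K_t$ be $K$ followed by $(t-a)E_{a+u(t-a)}$. Along a trajectory of the second piece, the $t$-derivative of the Hamiltonian is $\frac d{du}\big[uE_{a+u(t-a)}(z(u))\big]$. Hence $Q_t=E_t\circ\varphi_t$. Near $N^0_t$ we have $dQ_t=g_t^*\alpha^1_t-\alpha^0_t$, so \eqref{Q} follows from \eqref{exact} and the connectedness of $G$. Finally, the turning functions of $K_t$ and $g_t$ agree, because they are continuous, congruent modulo $2\pi$, and equal at $t=a$.
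\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{The distance and property (c).} Let $K$ carry $N$ to $N'$, and let $H,H'$ vanish near $N,N'$ respectively. The Hamiltonians $K\cat H'$ and $(H'\circ\varphi_K)\cat K$ have the same mean and generate homotopic paths. By (c2),
\[
\ell(K\cat K';N)\le c(H\cat K\cat H'\cat K')\le c(H\cat K)+c(H'\cat K').
\]
This gives the triangle inequality for $d$. Symmetry and $d(N,N)\le0$ are clear.

Every edge of $N$ lies on a noncontractible simple cycle. Indeed, let $C$ be one such cycle. The graph $G$ is $2$-connected, so an edge outside $C$ lies on a path that meets $C$ exactly at its two distinct ends. At least one of the two new cycles is noncontractible.

Round off the corners of such a cycle to get a smooth curve $L$ on which $H$ and $H'\circ\varphi_K$ vanish. By (c2) and (c5),
\begin{equation}\label{lower}
c(H\cat K)\ge c_L(K),\qquad c(H'\cat\bar K)=c\big(\bar K\cat(H'\circ\varphi_K)\big)\ge c_L(\bar K).
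\end{equation}
The sum is nonnegative, so $d\ge0$. In the situation of (c), take the cycle through the given edge. Round it off so slightly that $L\cap D=N\cap D$ and $\varphi_K(L)\cap D=\emptyset$. Then the sum is at least $A$, by (c5).

\smallskip
\textbf{Property (b).} Normalize $f$ to vanish at a fixed vertex. By Lemma \ref{ext}, $-f$ extends to a Hamiltonian $K$ carrying $N_0$ to $N_1$. After a cut-off, $\osc K$ exceeds $\osc f$ by as little as we like. By (c1), $d(N_0,N_1)\le c(K)+c(\bar K)\le\int\osc K\,du$.

\smallskip
\textbf{Property (a).} We may assume that some $K$ carries $N^0_a$ to $N^1_a$. Let $K_t$ be as in Lemma \ref{path} and write $\varphi_t=\varphi_{K_t}$.

\emph{Step 1: test Hamiltonians.} Take the curves parallel to the edges of $N^0_a$ at distance $\delta$, and round off convexly the corners where they meet. They bound a smooth neighborhood $U_\delta$ of $N^0_a$. Let $H$ equal $0$ on $U_\delta$ and $-R$ beyond a very thin outer collar of $\partial U_\delta$. In the open collar let $H$ be a function of the distance to $\partial U_\delta$ with negative derivative. Put
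\[
H_t=H\circ(\rho^0_t)^{-1},\qquad F_t=H_t\cat K_t.
\]
Any Hamiltonian that vanishes near $N^0_t$ is at least $H_t$ when $\delta$ is small and $R$ is large. By (c1), $c(F_t)\to\ell(K_t;N^0_t)$ as $\delta\to0$ and $R\to\infty$.

\emph{Step 2: location of the orbits.} An orbit of $F_t$ follows $H_t$ from a point $z$ to a point $w$, and then follows $K_t$ from $w$ back to $z$. If $H_t(z)=-R$, then $w=z$ and the action is $-R$ plus the action of an orbit of $K_t$. The latter is bounded independently of $t,\delta,R$. On the other hand, (c1) and (c5) give $c(F_t)\ge-\max|K_t|$. So for large $R$, every orbit of action $c(F_t)$ has $H_t(z)>-R$.

Consider such an orbit, and assume that no vector turns along it by a negative angle. The orbit lies in $S$ and is contractible there, so rotation can be measured in the flat charts. Below, $o(1)$ refers to $\delta\to0$ and is uniform in $t$, $R$ and the orbit. Since $\partial_tH_t=-dH_t(X^0_t)=\alpha^0_t(X_{H_t})$, we have
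\begin{equation}\label{der}
\int_0^1\partial_tF_t\,du=\int_z^w\alpha^0_t+Q_t(w),
\end{equation}
where the integral on the right is taken along the trajectory of $H_t$.

\emph{Step 3: the sign.} Suppose first that $H_t(z)<0$. The trajectory runs along a level curve of $H_t$ with the network on its left. It shadows a path in $N^0_t$ from a point $y'$ near $z$ to a point $y$ near $w$. Let $\Theta$ be the angle by which its tangent turns. The angles of the network are less than $\pi$, and $d\rho^0_t$ is a rotation at the junctions. Therefore, up to $o(1)$, \emph{the trajectory turns clockwise whenever it passes a junction}. It follows that
\begin{equation}\label{turn}
\Theta\le\int_{y'}^yk\,ds+o(1),\qquad
\int_z^w\alpha^0_t=-\int_{y'}^yk\,ds-r^0(y)+r^0(y')+o(1).
\end{equation}
The errors do not accumulate if the trajectory winds many times. For a complete circuit the second relation is exact, because $\alpha^0_t$ is closed. Also, for a complete circuit $\Theta$ equals $\oint k\,ds$ minus the sum of the exterior angles, because both numbers lie in $2\pi\mathbb Z$ and they differ by $o(1)$.

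The linearized flow of $H_t$ transports the vector $X_{H_t}(z)$ to $X_{H_t}(w)$, and so turns it by $\Theta$. The flow of $K_t$ then turns it by $\vartheta_t(y)+o(1)$. Indeed, either this vector is almost tangent to an edge at $y$, or $y$ is close to a junction, where all vectors turn by the same angle. Our assumption on the orbit gives
\begin{equation}\label{index}
\Theta+\vartheta_t(y)\ge-o(1).
\end{equation}

If $H_t(z)=0$, then $w=z$ and the linearized flow of $H_t$ is the identity. Let $y=y'$ be a nearest point of $N^0_t$, put $\Theta=0$, and use a vector parallel to an edge at $y$. Then \eqref{turn} and \eqref{index} hold again.

In both cases \eqref{Q}, \eqref{der}, \eqref{turn} and \eqref{index} yield
\begin{align*}
\int_0^1\partial_tF_t\,du&=-\int_{y'}^yk\,ds-\vartheta_t(y)+r^0(y')-r^1(\varphi_t(y))+\kappa(t)+o(1)\\
&\le\max r^0-\min r^1+\kappa(t)+o(1).
\end{align*}

\emph{Step 4: conclusion.} Apply Lemma \ref{vary}, and let $\delta\to0$ and $R\to\infty$. We get
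\[
\ell(K_b;N^0_b)\le\ell(K;N^0_a)+\int_a^b(\max r^0-\min r^1+\kappa)\,dt.
\]
For the family $\bar K_t$, the functions $Q_t$ and $\vartheta_t$ are replaced by $-Q_t\circ\varphi_t^{-1}$ and $-\vartheta_t\circ\varphi_t^{-1}$. So \eqref{Q} holds with the two flows interchanged and with $-\kappa$ in place of $\kappa$. The same argument gives
\[
\ell(\bar K_b;N^1_b)\le\ell(\bar K;N^1_a)+\int_a^b(\max r^1-\min r^0-\kappa)\,dt.
\]
Add the two inequalities and take the infimum over $K$.
\end{proof}

\section{Proof of Theorem \ref{rough}}\label{pfrough}

\begin{lem}\label{small}
Let $\sigma$ be a continuous network of zero area and let $\eta>0$. If two networks $N^0,N^1$ have the same cyclic orders and are uniformly close enough to $\sigma$, then:
\begin{enumerate}
\item[(i)] they are ambient isotopic in $S$;
\item[(ii)] the flux between them is at most $\eta$ in absolute value on each simple cycle;
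\item[(iii)] if the flux vanishes, then $d(N^0,N^1)\le4\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\eta<|M|/2$. By the Schoenflies theorem, $\sigma(G)$ is the image of a polygonal graph under a homeomorphism of $S$, which can be taken to be a diffeomorphism off that graph. Images of regular neighborhoods give smooth compact neighborhoods $U\subset\operatorname{int}\Sigma$ of $\sigma(G)$. We fix $\Sigma$ with $|\Sigma|<\eta$, and will take $|U|$ much smaller. The surface $\Sigma$ consists of discs around the vertices of $\sigma(G)$ and one band $B_e$ for each of its edges. In topological coordinates $B_e=[-2,2]\times[-1,1]$, the set $\sigma(G)\cap B_e$ is $\{y=0\}$, and $U\cap B_e$ is a thinner horizontal strip.

\emph{Cross-cuts.} If $N^i$ is close enough to $\sigma$, then it lies in $\operatorname{int}U$, and exactly one component of $N^i\cap B_e\cap\{|x|<1\}$ runs from $x=-1$ to $x=1$. The other components stay near $x=\pm1$. So there is a smooth arc $c^i_e\subset\{|x|<1\}$, from the bottom to the top of $B_e$, that meets $N^i$ once and transversally. We choose it equal to $\{x=0\}$ outside a compact subset of $\operatorname{int}U$.

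Cutting $U$ along the arcs $c^i_e$ gives discs. Since $G$ is connected, every component of $N^i$ in one of these discs reaches its boundary. Hence $N^i$, the arcs $c^i_e$ and $\partial U$ divide $U$ into cells. The two cell decompositions have the same graph and the same cyclic orders. Also, any two junctions are locally diffeomorphic, by the coordinates in Lemma \ref{ext}. So there is a diffeomorphism $h$, supported in $\operatorname{int}U$, with $h(N^0)=N^1$ and $h(c^0_e)=c^1_e$. It is the product of a diffeomorphism supported in the bands and one supported in the discs $\Sigma\setminus\bigcup c^0_e$. Thus it is isotopic to the identity, which proves (i).

\emph{Areas.} Let $\Gamma=N^0\cup\bigcup c^0_e\cup\partial\Sigma$ and $\beta=h^*\lambda-\lambda$. The integral of $\beta$ around a component $Z$ of $\Sigma\setminus\Gamma$ is $|h(Z)|-|Z|$. Its integral along $c^0_e$ is the signed area between $c^0_e$ and $c^1_e$. Both are at most $|U|$ in absolute value. These chains generate $H_1(\Gamma,\partial\Sigma)$, and only finitely many combinatorial types of $\Gamma$ occur. So the class of $\beta$ in $H^1(\Gamma,\partial\Sigma)$ is $O(|U|)$. This proves (ii).

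Now suppose that the flux vanishes, so that $\beta=df$ on $N^0$. The point $x_e=c^0_e\cap N^0$ divides $c^0_e$ into two halves. For each half, oriented towards $x_e$, consider the number $\int\beta-f(x_e)$. The differences of these numbers are periods of $\beta$ on $H_1(\Gamma,\partial\Sigma)$. After adding a constant to $f$, all of them are therefore $O(|U|)$. Each half crosses a disc in $B_e\setminus U$ that can be fixed independently of $U$. If $|U|$ is small, we can modify $h$ in these discs, pushing the halves sideways, so that all the numbers vanish. Then $\beta=df$ on all of $\Gamma$, with $f=0$ near $\partial\Sigma$.

Extend $f$ to $\Sigma$ as in Lemma \ref{ext}, keeping it zero near $\partial\Sigma$. The form $\beta-df$ is a primitive of $h^*\omega-\omega$ that restricts to zero on the edges of $\Gamma$. The corresponding Moser vector field is tangent to the edges and vanishes at the vertices. We obtain an area preserving diffeomorphism $\varphi$, supported in $\operatorname{int}\Sigma$, that maps each edge of $\Gamma$ onto its image under $h$.

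\emph{Fragmentation.} The arcs $c^0_e$ and $\varphi(c^0_e)$ cut $B_e$ into pieces of the same areas, because now $\int_{c^0_e}\beta=0$. By Moser's theorem there is an area preserving $\varphi_1$, supported in the open bands, that equals $\varphi$ near every $c^0_e$. Then $\varphi_1^{-1}\varphi$ is supported in the disjoint open discs $\operatorname{int}\Sigma\setminus\bigcup c^0_e$. A compactly supported area preserving diffeomorphism of a disc is generated by a Hamiltonian supported in that disc. By (c2) and (c4), $\varphi=\varphi_K$ with $c(K)+c(\bar K)\le4\eta$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
(i) Let $N'_t$ be a second flow. Along a simple cycle, $\frac d{dt}\oint\lambda=-\oint k\,ds$. The last integral is determined by the rotation number of the cycle and by its corner angles. By Lemma \ref{small}(i), it is the same for both flows when $t$ is small. So the flux between $N_t$ and $N'_t$ is constant for small $t$, and it vanishes by Lemma \ref{small}(ii). Theorem \ref{main}(a) and Lemma \ref{small}(iii) give
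\[
d(N_t,N'_t)\le d(N_\tau,N'_\tau)\to0\qquad\text{as }\tau\to0.
\]
We conclude by Theorem \ref{main}(c).

(ii) Given $\eta$, Lemma \ref{small} applies to $N^n_\tau$ and $N_\tau$ for all large $n$ and all sufficiently small $\tau$, depending on $n$. Theorem \ref{main}(a) then gives $d(N^n_t,N_t)\le4\eta$ for every $t$.
\end{proof}

\section{Proof of Theorem \ref{honey}}\label{pfhoney}

We construct a flow with defect $O(\epsilon^3)$ and compare the true flow with it.

\medskip
\noindent\textbf{Formal solution.} We look for the edge with label $[x,x+\epsilon e_j]$ in the form
\[
\gamma_j(y)=\Psi(x)+\epsilon L_j(x)\int_0^y\tau_j(x,y')\,dy',\qquad \tau_j=e_j\,e^{i(\theta(x)+\epsilon\psi_j(x,y))},
\]
where $y\in[0,1]$ and $\psi_j(x,0)=0$. All unknowns are defined for every $x\in\TT$ and also depend on $t$. The three edges leave $\Psi(x)$ at angles of $120^\circ$. With two more unknowns $w\in\cc$ and $\zeta\in\rr$, we impose
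\begin{align}
L_j\int_0^1\tau_j\,dy&=\frac{\Psi(x+\epsilon e_j)-\Psi(x)}\epsilon+w(x+\epsilon e_j),\label{E1}\\
\partial_y\psi_j&=L_j\,\omega(\tau_j,\partial_t\gamma_j),\label{E2}\\
\psi_j(x,1)&=\frac{\theta(x+\epsilon e_j)-\theta(x)}\epsilon+\zeta(x+\epsilon e_j).\label{E3}
\end{align}
Equation \eqref{E2} is $k=V$. Equations \eqref{E1} and \eqref{E3} say that at their other ends the edges also meet, and do so at $120^\circ$.

At $\epsilon=0$, equation \eqref{E1} reads
\[
L_je_je^{i\theta}=e_j\partial\Psi+\bar e_j\bar\partial\Psi+w.
\]
Since $\bar e_j^{\,2}=e_j$, for $\Psi=\Phi$ it is solved by
\[
\theta=\arg\partial\Phi,\qquad w=e^{2i\theta}\,\overline{\bar\partial\Phi},\qquad L_j=l_j.
\]
The linearization of these six real equations in $(\theta,L_j,w)$ is invertible. Indeed, an element of its kernel satisfies $(\dot L_j+il_j\dot\theta)e_je^{i\theta}=\dot w$. Multiplying by $\bar e_j$ and summing gives $\dot\theta=0$. Then the three vectors $\dot L_je_j$ are equal, so they vanish.

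Next, \eqref{E2} at $\epsilon=0$ gives $\psi_j=y\,\omega(D\Phi\,e_j+w,\partial_t\Phi)$, and \eqref{E3} becomes
\[
\omega(D\Phi\,e_j+w,\partial_t\Phi)=d\theta(e_j)+\zeta.
\]
As $\sum e_j=0$, this is equivalent to $\zeta=\omega(w,\partial_t\Phi)$ together with \eqref{limit}.

Now expand all unknowns in powers of $\epsilon$. The coefficients of order $m\geq1$ must solve the linearization of the system at $\epsilon=0$, with smooth right sides determined by the earlier coefficients. We eliminate the coefficients of $\theta,L_j,w,\psi_j,\zeta$ as above. What remains is the linearization of \eqref{limit} for the coefficient $\xi$ of $\Psi$, with a given smooth one-form $g$ on the right. In terms of $\beta=\omega(\xi,D\Phi\,\cdot)$ it reads
\[
\partial_t\beta+d(B\beta)=g,\qquad B\beta=\omega(\partial_t\Phi,\xi)+\operatorname{Im}\frac{\partial\xi}{\partial\Phi}.
\]
We solve it by setting $\beta=\int_0^tg+df$, where $\partial_tf+B(df)=-B\int_0^tg$ and $f(\cdot,0)=0$. In terms of $F=f\circ\Phi^{-1}$, the principal part of $B(df)$ is
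\[
-2F_{z\bar z}-2\operatorname{Re}\Big(F_{\bar z\bar z}\,\overline{\bar\partial\Phi}\big/\partial\Phi\Big).
\]
Since $|\mu|<1$, the equation for $f$ is linear and uniformly parabolic. It has a smooth solution on $[0,T]$. Thus \eqref{E1}--\eqref{E3} can be solved to all orders.

\medskip
\noindent\textbf{Approximate flow.} Truncate the series so that the equations hold up to $O(\epsilon^5)$, with all derivatives. Correct each edge near $y=1$ with a fixed cut-off function, so that the edges meet exactly and at $120^\circ$. Then $V-k=O(\epsilon^4)$.

In the middle of each edge add a normal bump of signed area $-\int_0^t\!\int(V-k)\,ds\,dt=O(\epsilon^5)$. This changes the curvature by $O(\epsilon^2)$ and leaves $\int k\,ds$ unchanged. After it, $V-k$ has integral zero on every edge. So $V-k=\partial_sr$, where $r$ vanishes at the vertices and $r=O(\epsilon^3)$.

Call the resulting family $\tilde N_t=\tilde N^\epsilon_t$. After dilation by $1/\epsilon$, it is locally $o(1)$-close in $C^1$ to a periodic honeycomb with edge lengths $l_j>0$. Since $\Phi$ is bi-Lipschitz, $\tilde N_t$ is embedded for small $\epsilon$. It is therefore a flow with defect $O(\epsilon^3)$, and it satisfies (ii) and (iii).

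\medskip
\noindent\textbf{Comparison.} Let $N_t$ be the flow from an initial network $N_0$ as in the statement. It exists for a short time, and stays smooth and embedded until the curvature blows up or an edge collapses \cite{GMP,MNPS}.

On both $N_t$ and $\tilde N_t$, the angle between the tangent and $e_j$ is a continuous real-valued function. So $V\,ds$ is exact, and each of the two families has zero flux with respect to its initial network. By Lemma \ref{small}, $d(N_t,N_0)$ and $d(\tilde N_t,\tilde N_0)$ tend to zero with $t$. Theorem \ref{main}(a) now gives, for as long as $N_t$ exists in $[0,T]$,
\begin{equation}\label{dsmall}
d(N_t,\tilde N_t)\le d(N_0,\tilde N_0)+C\epsilon^3=o(\epsilon^2).
\end{equation}

Say that two networks are \emph{$\eta$-close} if, after dilation by $1/\epsilon$, corresponding edges parametrized with constant speed on $[0,1]$ differ by at most $\eta$ in $C^1$. We claim that there are small $\eta,\tau>0$, independent of $\epsilon$, with the following property.

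\smallskip
\emph{If $N_{t_0}$ is $\eta$-close to $\tilde N_{t_0}$, then the flow exists up to time $t_0+2\tau\epsilon^2$ and moves by at most $C\sqrt\tau\epsilon$ in the meantime. Moreover, $N_t$ is $o(1)$-close to $\tilde N_t$ when $\tau\epsilon^2\le t-t_0\le2\tau\epsilon^2$ and $t\leq T$, uniformly in $t_0$.}
\smallskip

Applying the claim at $t_0=0,\tau\epsilon^2,2\tau\epsilon^2,\dots$ proves the theorem.

To prove the claim, lift the networks to the plane. The Gaussian integrals of a standard triod are at most $3/2$. So if $\eta$ is small, those of $N_{t_0}$ are at most $7/4$ at all scales below a small multiple of $\epsilon$. By the monotonicity formula, this bound persists for a time comparable to $\epsilon^2$.

We use the local regularity theorem \cite[Theorem 1.3]{INS}. It concerns a smooth flow with angles of $120^\circ$ in a parabolic ball of radius $\rho$. If the Gaussian density ratios are bounded by a constant less than $2$, and no loop is shorter than a fixed multiple of $\rho$, then $|k|\le C/\rho$ in the ball of half the radius. In our case this gives $|k|\le C/\sqrt{t-t_0}$ for as long as the vertices have moved by less than a third of the shortest edge. The speed of a junction is at most $C\max|k|$. So every edge stays within $C\sqrt{t-t_0}$ of its position at time $t_0$. For small $\tau$ this proves the first assertion.

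Suppose that the second assertion fails along a sequence $\epsilon\to0$. Dilate by $1/\epsilon$ around an edge where it fails. Along a subsequence, $\tilde N_t$ converges to a periodic honeycomb $\tilde N^\infty$. By the curvature bound, $N_t$ converges locally in $C^1$ to a network $N^\infty$ with angles of $120^\circ$ and density at most $7/4$.

Let $p$ be an interior point of an edge of $N^\infty$. By the density bound, no other part of $N^\infty$ passes through $p$. So the dilated networks eventually meet a small fixed disc around $p$ in a single arc. If $p\notin\tilde N^\infty$, Theorem \ref{main}(c) gives $d(N_t,\tilde N_t)\ge c\epsilon^2$, contradicting \eqref{dsmall}. Hence $N^\infty\subset\tilde N^\infty$.

Each edge of $N^\infty$ is then a $C^1$ curve in a honeycomb that ends at triple junctions, so it is an edge of that honeycomb. It lies within $\eta+C\sqrt\tau$ of the edge with the same label. For small $\eta$ and $\tau$ it must equal that edge. This contradiction proves the claim. \qed

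\section{Proof of Corollary \ref{triods}}\label{pfcor}

A rectifiable triod has zero area. The flux between two doubled triods vanishes, since the contributions of the two copies cancel. Uniqueness and continuous dependence therefore follow from Theorem \ref{rough}. For existence we use the following observation, where $|\cdot|$ denotes length.

\smallskip
$(*)$ \emph{Let $\calT^n$ consist of three paths from a common point to $P^1,P^2,P^3$. Suppose that $\calT^n$ lies in an $o(1)$-neighborhood of $\calT_0$ and that $\limsup|\calT^n|\le|\calT_0|$. Then $\calT^n\to\calT_0$ uniformly, in constant speed parametrizations.}
\smallskip

Indeed, a subsequential limit consists of three paths in the tree $\calT_0$ from a point $O'$ to the $P^i$. Their total length is at least $|\calT_0|$. Equality holds only if $O'=O$ and the paths are the three arcs.

Inscribe fine polygons in the arcs and discard superfluous parts. This gives polygonal trees that join the $P^i$ and have length at most $|\calT_0|$. By $(*)$ they are triods. Round off their corners, and make them straight with angles of $120^\circ$ near the junction. We obtain smooth triods $\calT^n_0$ that satisfy the hypotheses of $(*)$.

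By \cite{MNT,MMN}, their flows $\calT^n_t$ are smooth and embedded for as long as the lengths of the edges stay away from zero. The total length decreases. Comparison with shrinking circles keeps $\calT^n_t$ within $\sqrt{2t}$ of $\calT^n_0$, since a first contact cannot occur at the junction or at an end-point. By $(*)$,
\begin{equation}\label{attain}
\calT^n_t\to\calT_0\quad\text{uniformly as }n\to\infty\text{ and }t\to0.
\end{equation}
So for large $n$ the flows exist on a common interval $[0,T]$, with edge lengths bounded below.

We have $\int_0^T\!\int k^2\,ds\,dt\le C$. By Fatou's lemma and a diagonal argument, there are a subsequence and times $t_j\to0$ such that $\int k^2\,ds$ is bounded in $n$ at each $t_j$. Bounds on $\int k^2\,ds$ and on the edge lengths at one time give bounds on all derivatives of the curvature on compact subsets of a definite subsequent interval; see \cite[\S3]{MNT} and \cite[\S5]{MNPS}. So a further subsequence converges smoothly to an immersed flow on a short open interval after each $t_j$.

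This limit is embedded. Being a limit of embedded triods, it has no crossing, and its junction cannot touch an edge. By the strong maximum principle it meets $\partial\Omega$ only at its end-points. By the same principle, two arcs that touch would coincide until one of them reaches the junction or an end-point, and this has just been excluded.

By \cite{MMN} the limit continues smoothly while its edge lengths stay away from zero. By continuous dependence for smooth solutions, $\calT^n_t$ keeps converging to it, so these lengths stay bounded below up to time $T$. Thus $\calT^n_t$ converges on $(0,T]$ to a flow. By \eqref{attain} this flow starts from $\calT_0$. \qed

\section{Further Comments}\label{fin}

We end with some questions that our method does not answer.

\begin{enumerate}
\item \textbf{Topological changes.} If two flows switch neighbors at different times, the areas of corresponding faces evolve at different rates and $d$ becomes infinite. A version of Theorem \ref{main} that allows unequal areas would be a first step towards an estimate across such events.

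\item \textbf{Existence for infinite length.} Theorem \ref{rough} needs no length bound, but our existence result does. We do not know an analogue for networks of the length estimate in \cite{La1}.

\item \textbf{Defects in hexagonal networks.} Theorem \ref{honey} requires well-prepared data and stops when some $l_j$ reaches zero. After that one expects cells with five and seven sides. It would be interesting to find the continuum limit in their presence.

\item \textbf{The Allen--Cahn equation.} Is there a form of Theorem \ref{main} for the vector-valued Allen--Cahn equation, with an error that vanishes with the width of the interface? It could lead to a relaxation, in the sense of \cite{Sa}, of the flows in Corollary \ref{triods}.
\end{enumerate}

\end{document}
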